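\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\begin{document}

\title[Wave maps on curved space-times]{\bf Small energy regularity for wave maps on (2+1)-dimensional curved space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A wave map from a smooth globally hyperbolic space-time of dimension 2+1 into the 2-sphere or the hyperbolic plane can become singular only if an absolute amount of energy concentrates in a backward light cone. In particular, smooth data of small energy on any complete surface $\Sigma$ have a global smooth solution on $\R\times\Sigma$. On Minkowski space this is due to Tao and Krieger. On curved space-times Gavrus, Jao and Tataru obtained local well-posedness above the energy norm. The proof uses the temporal gauge and estimates in which time is integrated first, as in Pecher's work on the Maxwell-Klein-Gordon equations, with the lines $x=\mathrm{const}$ replaced by arbitrary causal curves.
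\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{{\it 2020 Mathematics Subject Classification:} 35L71, 58J45}

\section{Introduction and main results}
\noindent We study the wave map equation
\begin{equation}\label{WM}
\operatorname{tr}_g\nabla du=0\,,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1)\,,
\end{equation}
for $u:\cM\to\cN$. The target $\cN$ is a complete surface of constant curvature $\kappa=\pm1$, for example $\mathbb S^2$ or $\mathbb H^2$. The domain is $\cM=\R\times\Sigma$ with a smooth metric
$$ g=e^{2\varphi}(-dt^2+h)\,, $$
where $h=h(t)$ is a family of Riemannian metrics on the surface $\Sigma$ and all slices $\{t\}\times\Sigma$ are Cauchy surfaces. Every globally hyperbolic space-time of dimension 2+1 has this form \cite{BS}. The energy in a subset $\mathcal D$ of a slice is
$$ E(u,\mathcal D)=\frac12\int_{\mathcal D}\big(|\partial_tu|^2+|d_xu|_h^2\big)\,d\mu_h\,. $$
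It is invariant under scaling, so the problem is energy critical. For $\cN=\mathbb H^2$, equation (\ref{WM}) is one half of the Einstein vacuum equations with a spacelike Killing field. In this paper the metric is given.

Most earlier results concern Minkowski space. Local well-posedness in $H^s(\R^2)$, $s>1$, is due to Klainerman and Selberg \cite{KS}, and Tataru \cite{Ta1} reached the critical Besov space. Global regularity for small energy was proved by Tao \cite{T1} for spheres, by Krieger \cite{K} for $\mathbb H^2$ and by Tataru \cite{Ta2} for general targets. For large data see Sterbenz and Tataru \cite{ST} and Krieger and Schlag \cite{KrS}. The critical results use function spaces built on the Fourier transform and on null hyperplanes.

On curved backgrounds, small data at the critical regularity were treated by Lawrie \cite{L} in four space dimensions and by Lawrie, Oh and Shahshahani \cite{LOS} on hyperbolic spaces of dimension at least four, where Strichartz estimates suffice. In two dimensions there are critical results for equivariant maps, see for instance \cite{AGS}. The closest work without symmetry is that of Gavrus, Jao and Tataru \cite{GJT}, who proved local well-posedness in $H^s\times H^{s-1}$ for $s>1$. This gives no control of the life span by the energy. As far as we know, the analogue of the theorems of Tao and Krieger has remained open.

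We prove this analogue here. Our argument shares features with the method of Pecher \cite{P} for the Maxwell-Klein-Gordon equations, which builds on Tao \cite{T2}. In temporal gauge a part of the potential solves an ordinary differential equation in $t$ with a quadratic source. It is measured in a norm adapted to the lines $x=\mathrm{const}$, and the source is controlled by Tataru's $L^p_xL^2_t$ estimate \cite{KMBT}, in which one integrates along these lines first. For wave maps the whole connection form solves such an equation. We also integrate in time first, but along all causal curves. The null structure supplies weights which allow this without loss of derivatives (Lemma \ref{trace}). The resulting norms are defined in physical space and make sense for any metric.

We borrow several ideas. The differentiated system in a moving frame is standard, see \cite{SS2,K}, and the combinations $\psi_1\pm i\psi_2$ below are those of Belavin and Polyakov \cite{BP}. They lead to a system of Chern-Simons-Dirac type. Such systems were studied, with constant coefficients and above the critical regularity, in \cite{HO,BCM,P1}. Plane wave decompositions, characteristic energies and truncated free waves underlie the null frame spaces of \cite{Ta1}. Averaging winding numbers over the flow lines of a vector field goes back to Arnold \cite{A}.

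Greek indices take the values $0,1,2$ and Latin indices the values $1,2$, with $x^0=t$. We write $\sigma^0=I$, and $\sigma^1,\sigma^2$ for the first two Pauli matrices. The distance on $\T=\R/2\pi\mathbb Z$ is $|\alpha-\beta|$, and
$$\omega_\alpha=(\cos\alpha,\sin\alpha)\,,\qquad \be(\alpha)=2^{-\frac12}(1,e^{i\alpha})^T\,,$$
so that $(\omega_\alpha\cdot\sigma)\be(\alpha)=\be(\alpha)$. Constants in $\lesssim$ are absolute.

We call $g$ \emph{almost flat} if $\Sigma=\R^2$, the functions $h-I$ and $\varphi$ are supported in $|(t,x)|\le4$, and their $C^{k_0}$ norms are at most $\delta$. Here $k_0$ is a large and $\delta$ a small absolute constant. We then put $\cM_T=[0,T]\times\R^2$, $0<T\le1$. The symbol $O(\delta)$ denotes smooth functions which depend only on $g$, vanish for $|x|\ge6$, and have $C^{k_0-5}$ norm $\lesssim\delta$. Smooth data are \emph{admissible} if $u_0$ is constant and $u_1=0$ outside a compact set.

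For a vector field $J$ on $\cM_T$ we define
$$\star J=J^0dx^1\wedge dx^2+J^1dx^2\wedge dt+J^2dt\wedge dx^1$$
and the one-form
$$ C[J]=(K_j*J^0)\,dx^j-(K_j*J^j)\,dt\,,\qquad K(x)=\frac{(-x^2,x^1)}{2\pi|x|^2}\,, $$
with convolution in $x$. Since $\partial_1K_2-\partial_2K_1$ is the Dirac mass, $dC[J]=\star J$ whenever $\partial_\mu J^\mu=0$.

Let $g$ be almost flat and let $u$ be a smooth solution on $\cM_T$ with admissible data. Put $e_0=\partial_t$ and $e_a=e_a^j\partial_j$, where $(e^j_a)=h^{-\frac12}$, and let $e^\mu$ be the dual frame. An orthonormal frame of $u^*T\cN$ identifies the fibres with $\mathbb C$ and the covariant derivative with $D=d-iA$, where $A$ is a real one-form. The functions $\psi_\mu=du(e_\mu)$ satisfy
\begin{gather*}
D_{e_0}\psi_0-D_{e_1}\psi_1-D_{e_2}\psi_2=O(\delta)\psi\,,\qquad D_{e_\mu}\psi_\nu-D_{e_\nu}\psi_\mu=O(\delta)\psi\,,\\
dA(e_\mu,e_\nu)=\kappa\operatorname{Im}(\overline{\psi}_\mu\psi_\nu)\,.
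\end{gather*}
We define $\Psi=(\Psi^+,\Psi^-)$ by
$$ \Psi^+=\frac{(\det h)^{\frac14}}2\binom{\psi_0}{-\psi_1-i\psi_2}\,,\qquad \Psi^-=\frac{(\det h)^{\frac14}}2\binom{-\psi_1+i\psi_2}{\psi_0}\,. $$
Then $\|\Psi(t)\|_{L^2}^2$ is the energy at time $t$. Further let
$$ \Gamma^0=I\,,\quad\Gamma^j=e^j_a\sigma^a\,,\quad L=\Gamma^\mu\partial_\mu+\tfrac12(\partial_j\Gamma^j)\,,\quad J(w,w')^\mu=w'^*\Gamma^\mu w\,, $$
and $J(w)=J(w,w)$. The field $J(w)$ is causal and future directed or zero, and $\partial_\mu J(w)^\mu=2\operatorname{Re}(w^*Lw)$. On pairs of spinors $L$ acts componentwise. The equations for $\psi$, and the identity
$$ \big(\Psi^{-*}\sigma^\mu\Psi^--\Psi^{+*}\sigma^\mu\Psi^+\big)_{\mu=0,1,2}=(\det h)^{\frac12}\operatorname{Im}\big(\overline\psi_1\psi_2,\overline\psi_2\psi_0,\overline\psi_0\psi_1\big)\,, $$
give the system
\begin{align}
\label{D} L\Psi&=iA_\mu\Gamma^\mu\Psi+B\Psi\,,\\
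\label{CS} dA&=\star\cJ\,,\qquad \cJ=\kappa\big(J(\Psi^-)-J(\Psi^+)\big)\,,
\end{align}
with a $4\times4$ matrix $B=O(\delta)$. In particular $\partial_\mu\cJ^\mu=0$.

We rotate the frame at $t=0$ so that $A_j(0)=K_j*\cJ^0(0)$, and extend it by parallel transport in $t$. This is the temporal gauge: $A_0=0$ and $\partial_t(A_1,A_2)=(\cJ^2,-\cJ^1)$. Equivalently,
\begin{equation}\label{temp}
A=C[\cJ]-d\int_0^tC[\cJ]_0(t',x)\,dt'\,,
\end{equation}
because both sides have the same time component, exterior derivative and initial value.

For general $g$ and $p\in\cM$ let $\cK(p)$ be the part of the causal past of $p$ in $\{t\ge0\}$, and let $\cK_t(p)$ be its section at time $t$. Neighbourhoods are taken in $\{t\ge0\}$.

\begin{theorem}\label{Theorem}
There are absolute constants $k_0,\delta,\epsilon_1,\epsilon_0>0$ with the following properties.\\
1. Let $g$ be almost flat. Admissible data of energy at most $\epsilon_1$ have a smooth solution on $[0,1]\times\R^2$, and
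\begin{equation}\label{H1}
\sup_{0\le t\le1}\|\Psi(t)\|_{H^1}\lesssim\|\Psi(0)\|_{H^1}\,.
\end{equation}
Any two such solutions satisfy
\begin{equation}\label{Lip}
\sup_{0\le t\le1}\|\Psi(t)-\Psi'(t)\|_{L^2}\lesssim\|\Psi(0)-\Psi'(0)\|_{L^2}\,.
\end{equation}
2. Let $g$ be arbitrary, $t(p)>0$, and let $u$ be a smooth solution of (\ref{WM}) in a neighbourhood of $\cK(p)\setminus\{p\}$. If
$$ \liminf_{t\uparrow t(p)}E(u,\cK_t(p))<\epsilon_0\,, $$
then $u|_{\cK(p)\setminus\{p\}}$ extends to a smooth solution of (\ref{WM}) in a neighbourhood of $\cK(p)$.\\
3. Let $\varphi$ and $h$ be independent of $t$. All smooth data with
$$ \frac12\int_\Sigma e^{\varphi}\big(|u_1|^2+|du_0|_h^2\big)\,d\mu_h<\epsilon_0\inf_\Sigma e^\varphi $$
have a unique smooth solution on $\R\times\Sigma$.
\end{theorem}
\noindent{\bf Remarks:}
\begin{itemize}
\item For $\varphi=0$, part 3 applies to every complete surface $(\Sigma,h)$. There is no condition on curvature, injectivity radius or trapped geodesics, and $\epsilon_0$ does not depend on $\Sigma$.
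\item For a time dependent metric, Gronwall's lemma bounds the growth of the energy in $\cK(q)$ by a factor $C(g,q)$. The proof of part 3 then gives a smooth solution on $\cK(q)$ if the initial energy is less than $\epsilon_0/C(g,q)$.
\item For $\mathbb S^2$ some smallness is necessary even on flat space \cite{KST}. For $\mathbb H^2$ one expects regularity for all data, which we do not prove.
\item The subcritical result of \cite{GJT} allows rough metrics and general targets. We use the smoothness of $g$ for a parametrix, and the hypothesis on $\cN$ to obtain (\ref{CS}).
\end{itemize}

We now collect the tools. From the classical theory of semilinear wave equations (see \cite{SS1,So}) we use the following. Smooth data have a smooth solution near $t=0$, and a smooth solution on $\cK(q)$ is determined by its data on $\cK_0(q)$. For almost flat $g$ and admissible data, the solution is constant for large $|x|$ and can be continued as long as $du$ is bounded. From causality theory \cite[Ch.~14]{O} we use that the causal relation is closed, that $\cK(q)$ is compact, and that two distinct points which are causally but not chronologically related are joined by a null geodesic.

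Until the end of the proof of part 1 the metric is almost flat. The equation $LU=0$ has a unitary propagator $\mathcal U(t,t')$ on $L^2$, which propagates supports along causal curves. We call its solutions \emph{free waves}. By the method of characteristics, the problem
$$ \partial_tz_\alpha=|d_xz_\alpha|_h\,,\qquad z_\alpha(0,x)=-\omega_\alpha\cdot x $$
has a solution $z_\alpha=t-\omega_\alpha\cdot x+O(\delta)$ on $\cM_1\times\T$. Thus
\begin{equation}\label{dz}
dz_\alpha=\lambda\,(e^0-\cos\vartheta\,e^1-\sin\vartheta\,e^2)\,,\qquad\lambda=1+O(\delta)\,,\quad\vartheta=\alpha+O(\delta)\,.
\end{equation}
For $f:\R^2\to\mathbb C^2$ with $\widehat f\in C_0^\infty(\R^2\setminus\{0\})$ let
$$ H^f(\alpha,z)=\frac1{4\pi^2i}\int_\R e^{irz}\,\be(\alpha)^*\widehat f(-r\omega_\alpha)\operatorname{sgn}r\,dr\,,\qquad H^f_z=\partial_zH^f\,. $$

\begin{prop}\label{FIO}
If $b(x,\alpha)$ is smooth and independent of $x$ for $|x|\ge6$, then for $0\le t\le1$
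$$ \Big\|\int_\T b(x,\alpha)\,H^f_z(\alpha,z_\alpha(t,x))\,d\alpha\Big\|_{L^2_x}\lesssim\|b\|_{C^{k_0-10}}\|f\|_{L^2}\,. $$
For $t=0$ and $b=\be(\alpha)$ the integral equals $f$.
\end{prop}
This is the $L^2$ bound for Fourier integral operators of order zero with nondegenerate phase \cite[Ch.~IX, \S3]{St}. Indeed, the substitution $\xi=-r\omega_\alpha$ turns the parts $r>0$ and $r<0$ into two such operators. For $|x|\ge6$ they agree with bounded Fourier multipliers, and for bounded $x$ the frequencies $|\xi|\lesssim1$ are estimated by Cauchy-Schwarz. The last assertion follows from $\be(\alpha)\be(\alpha)^*+\be(\alpha+\pi)\be(\alpha+\pi)^*=I$.

A \emph{causal curve} is a Lipschitz map $\gamma:I\to\R^2$ on a compact interval $I\subset[0,1]$ with $\dot\gamma=v^ae_a(t,\gamma)$, $|v(t)|\le1$. We identify it with its graph. Put $\zeta(t,\alpha)=z_\alpha(t,\gamma(t))$. By (\ref{dz}),
$$ \partial_t\zeta=\lambda(1-v\cdot\omega_\vartheta)=s^2\,,\qquad s(t,\alpha):=(\lambda/2)^{\frac12}\big|(v,\sqrt{1-|v|^2})-(\omega_\vartheta,0)\big|\,. $$
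The triangle inequality in $\R^3$ gives an absolute $C_0\ge1$ with
\begin{equation}\label{s}
|s(t,\alpha)-s(t,\beta)|\le C_0|\alpha-\beta|\,,\qquad|\alpha-\beta|\le C_0\big(s(t,\alpha)+s(t,\beta)\big)\,.
\end{equation}
A \emph{profile of frequency} $N>0$ is a function $H$ on $\T\times\R$ whose Fourier transform in $z$ is smooth and supported in $N/2\le|r|\le2N$. We set $\|H\|_*=N^{\frac12}\|H\|_{L^2}$. If $\widehat f$ is supported in $N/2\le|\xi|\le2N$, then $H^f$ is such a profile and $\|H^f\|_*\lesssim\|f\|_{L^2}$. The next lemma takes the place of the $L^p_xL^2_t$ estimate in \cite{P}.

\begin{lemma}\label{trace}
Let $H$ and $G$ be profiles of frequencies $N$ and $M\le N$. Let $k(\alpha,\alpha')$ be either $\mathrm{p.v.}\cot\frac{\alpha-\alpha'}2$ or a function with $|k|\le1$. For every causal curve,
\begin{align}
\label{tr1}
\|H(\alpha,\zeta(t,\alpha))\|_{L^2_t(I,L^1_\alpha)}&\lesssim(1+N)^{-\frac16}\|H\|_*\,,\\
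\label{tr2}
\Big|\int_I\iint k\,H(\alpha,\zeta(t,\alpha))\,\frac{d}{dt}\overline{G(\alpha',\zeta(t,\alpha'))}\,d\alpha\,d\alpha'dt\Big|&\lesssim\Big(\frac MN\Big)^{\frac14}\|H\|_*\|G\|_*\,.
\end{align}
\end{lemma}
\begin{proof}
Since $\zeta$ is monotone in $t$, for every function $F$ and every $\alpha$
\begin{equation}\label{cv}
\int_Is(t,\alpha)^2|F(\zeta(t,\alpha))|^2dt\le\|F\|^2_{L^2(\R)}\,.
\end{equation}
By Bernstein's inequality $\|H\|_{L^2_\alpha L^\infty_z}\lesssim\|H\|_*$, which gives (\ref{tr1}) for $N\le1$. By (\ref{s}) the set $\{\alpha:s(t,\alpha)\le\rho\}$ has measure $\lesssim\rho$. Using (\ref{cv}) on its complement, we bound the left side of (\ref{tr1}) by a multiple of $(\rho^{\frac12}+\rho^{-1}N^{-\frac12})\|H\|_*$. For $N>1$ we choose $\rho=N^{-\frac13}$.

We turn to (\ref{tr2}). Normalize $\|H\|_{L^2}=M\|G\|_{L^2}=1$ and put $\epsilon=(M/N)^{\frac12}$. The required bound is then $\epsilon^{-\frac12}$. From now on $s,H,H_z$ are evaluated along the curve at the angle $\alpha$, and $s',G,G_z$ at the angle $\alpha'$. The integrand is
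$$ k\,(sH)\,\overline{s'G_z}+k\,(s'-s)\,H\,\overline{s'G_z}\,. $$
The first term contributes $\lesssim1$ by (\ref{cv}), because $k$ defines a bounded operator on $L^2(\T)$.

For the second term we cut $I$ into consecutive intervals $I_1,\dots,I_n$. An interval ends as soon as the minimum over $\alpha$ of the increment of $\zeta(\cdot,\alpha)$ on it reaches $1/N$, or when $I$ ends. There are finitely many, as $s$ is bounded. For $i<n$ the interval $\zeta(I_i,\alpha)$ has length at least $1/N$ for all $\alpha$. For every $i$ there is $\beta_i$ with $\|s(\cdot,\beta_i)\|^2_{L^2(I_i)}\le1/N$. With $\|\cdot\|_q$ the norm of $L^q(I_i)$, define
\begin{align*}
X_i(\alpha)&=\|sH\|_2+N^{-1}\|sH_z\|_2+N^{-\frac12}\|H\|_\infty\,,\\
Y_i(\alpha')&=\|s'G_z\|_2+M\|s'G\|_2+M^{\frac12}\|G\|_\infty\one_{\{\|s'\|_2^2\ge1/M\}}\,.
\end{align*}
For an interval $Z$ we have $\sup_Z|F|^2\le\int_Z(|Z|^{-1}|F|^2+2|F||F'|)$. We apply this to the non-overlapping intervals $\zeta(I_i,\alpha)$, $i<n$, and to those $\zeta(I_i,\alpha')$ which have length at least $1/M$. Together with (\ref{cv}) and Bernstein's inequality it gives
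\begin{equation}\label{XY}
\sum_i\|X_i\|_{L^2(\T)}^2+\sum_i\|Y_i\|^2_{L^2(\T)}\lesssim1\,.
\end{equation}
Fix $i$ and let $\rho=|\alpha-\beta_i|$, $\rho'=|\alpha'-\beta_i|$. We claim that
\begin{equation}\label{Ri}
R_i(\alpha,\alpha'):=\Big|k\int_{I_i}(s'-s)\,H\,\overline{s'G_z}\,dt\Big|\lesssim\frac{X_i(\alpha)Y_i(\alpha')}{\rho+\epsilon\rho'}\,.
\end{equation}
Hilbert's inequality then yields $\iint R_i\lesssim\epsilon^{-\frac12}\|X_i\|_{L^2}\|Y_i\|_{L^2}$, and (\ref{tr2}) follows from (\ref{XY}).

To prove (\ref{Ri}) put $\theta=(N|I_i|)^{-\frac12}$ and $b=s(\cdot,\beta_i)$. Then $\|b\|_2\le N^{-\frac12}$, and (\ref{s}) gives $\rho\le C_0(s+b)$, $\rho'\le C_0(s'+b)$ and $s\le b+C_0\rho$.\\
Case 1: $\epsilon\rho'\le2C_0(\rho+\theta)$. We have
$$ (\rho+\theta)\|H\|_2\lesssim\|sH\|_2+\big(\|b\|_2+\theta|I_i|^{\frac12}\big)\|H\|_\infty\lesssim X_i\,. $$
Since $|k(s'-s)|\lesssim1$, it follows that $R_i\lesssim X_iY_i/(\rho+\theta)$, which implies (\ref{Ri}).\\
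Case 2: $\epsilon\rho'>2C_0(\rho+\theta)$. Now $|k|\lesssim1/\rho'$ and
$$\|s'\|_2\ge C_0^{-1}\rho'|I_i|^{\frac12}-N^{-\frac12}\ge M^{-\frac12}\,,$$
so that $\|G\|_\infty\le M^{-\frac12}Y_i$. We integrate by parts:
$$ \int_{I_i}(s'-s)H\,\overline{s'G_z}\,dt=\big[H\overline G\big]_{\partial I_i}-\int_{I_i}s^2H_z\overline G\,dt-\int_{I_i}sH\,\overline{s'G_z}\,dt\,. $$
The first and third terms are $\lesssim\epsilon^{-1}X_iY_i$. Next, $\rho'\|G\|_2\lesssim\|s'G\|_2+\|b\|_2\|G\|_\infty\lesssim Y_i/M$. As $\rho\le\epsilon\rho'$, we obtain
$$ \|sG\|_2\lesssim\rho\|G\|_2+\|b\|_2\|G\|_\infty\lesssim(NM)^{-\frac12}Y_i\,. $$
Hence the second term is at most $NX_i\|sG\|_2\lesssim\epsilon^{-1}X_iY_i$. Thus $R_i\lesssim X_iY_i/(\epsilon\rho')$, which implies (\ref{Ri}).
\end{proof}

\section{Proof of the Theorem}
We first define the norm for the connection. For measurable $v:[0,T]\to\R^2$ with $|v|\le1$ let $\gamma^v_y$ solve $\dot\gamma=v^ae_a(t,\gamma)$, $\gamma(0)=y$. Every causal curve in $\cM_T$ is a piece of some $\gamma_y^v$, and the maps $y\mapsto\gamma^v_y(t)$ are uniformly bi-Lipschitz. For a one-form $A\in L^1_{loc}(\cM_T)$ and a vector field $J\in L^1(\cM_T)$ let
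$$ \|A\|_W=\sup_v\ \sup_{I\subset[0,T]}\Big\|\int_{\gamma^v_y|_I}A\Big\|_{L^\infty_y}\,,\qquad[J]=\|C[J]\|_W\,, $$
where $I$ runs over intervals. For continuous $A$ this is the supremum of $|\int_\gamma A|$ over all causal curves. For fixed $v$ and $I$ the map $J\mapsto\int_{\gamma_y^v|_I}C[J]$ is continuous from $L^1(\cM_T)$ to $L^1_{loc}(\R^2_y)$. Hence $[\,\cdot\,]$ is lower semicontinuous on $L^1(\cM_T)$. Since the lines $x=\mathrm{const}$ are causal, (\ref{temp}) implies
\begin{equation}\label{AJ}
\|A\|_W\le3[\cJ]\,,\qquad\|A'-A\|_W\le3[\cJ'-\cJ]\,,\qquad\|\partial_jA\|_W\le3[\partial_j\cJ]\,.
\end{equation}

There is no absolute value under the integral in $\|A\|_W$, but a change of gauge makes up for this. We say that a Hermitian matrix function $V$ is \emph{dominated} by $\tau$ if $\tau\ge0$ is a bounded Lipschitz function, nondecreasing along causal curves, with $\pm V\le\Gamma^\mu\partial_\mu\tau$ almost everywhere.

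\begin{lemma}\label{gauge}
Let $A$ be a real, bounded, Lipschitz one-form on $\cM_T$. There are real Lipschitz functions $\chi$ and $\tau$, vanishing at $t=0$ and bounded by $\|A\|_W$, such that $V=\Gamma^\mu(A_\mu-\partial_\mu\chi)$ is dominated by $\tau$.
\end{lemma}
\begin{proof}
Let $\phi^\pm(t,x)$ be the supremum of $\pm\int_\gamma A$ over the causal curves on $[0,t]$ with $\gamma(t)=x$. Then $|\phi^\pm|\le\|A\|_W$. Comparing curves with the same $v$ and different end points, we see that $\phi^\pm$ is Lipschitz in $x$. For $t'<t$,
$$ \phi^\pm(t,x)=\sup\Big\{\phi^\pm(t',\gamma(t'))\pm\int_\gamma A\ :\ \gamma\text{ causal on }[t',t],\ \gamma(t)=x\Big\}\,. $$
So $\phi^\pm$ is also Lipschitz in $t$, and $\phi^++\phi^-$ is nondecreasing along causal curves. At points of differentiability the covector $\xi=d\phi^\pm\mp A$ satisfies $\xi(e_0+v^ae_a)\ge0$ for all $|v|\le1$. This means that $\Gamma^\mu\xi_\mu=\xi(e_\mu)\sigma^\mu\ge0$. Now take $\tau=\frac12(\phi^++\phi^-)$ and $\chi=\frac12(\phi^+-\phi^-)$.
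\end{proof}

A Borel set $\Omega\subset\cM_T$ is a \emph{future set} if no causal curve leaves $\Omega$ as $t$ increases. An \emph{atom} is a function $\one_\Omega U$, where $\Omega$ is a future set and $U$ is a free wave with $\|U(0)\|_{L^2}\le1$. Let $S$ be the space whose unit ball is the closed convex hull of the atoms in $L^2(\cM_T)$. We use it both for spinors and for pairs of spinors. By unitarity and Duhamel's formula,
\begin{equation}\label{en}
\|w\|_{L^\infty_tL^2_x}\le\|w\|_S\le\|w(0)\|_{L^2}+\|Lw\|_{L^1_tL^2_x}\,.
\end{equation}
We write $L^{-1}G$ for the solution of $Lw=G$, $w(0)=0$.

\begin{proof}[{\bf Proof of Theorem \ref{Theorem}}]
{\bf Proof of part 1:} We reduce the assertion to two estimates, which hold uniformly for $T\le1$:
\begin{align}
\label{lin}\|L^{-1}(Vw)\|_S&\le\|\tau\|_{L^\infty}\|w\|_S\qquad\text{if $V$ is dominated by $\tau$}\,,\\
\label{bil}[J(w,w')]&\lesssim\|w\|_S\|w'\|_S\,.
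\end{align}
Assume them for the moment. Suppose that $w\in C^0([0,T],L^2)$ solves $Lw=(iV+B)w+G$ with $G\in L^1_tL^2_x$, where $V$ is dominated by some $\tau\le\frac14$. Then $\|w\|_S<\infty$ by (\ref{en}). Since $|B|\le\frac14$, (\ref{en}) and (\ref{lin}) give
\begin{equation}\label{sol}
\|w\|_S\le2\|w(0)\|_{L^2}+2\|L^{-1}G\|_S\,.
\end{equation}
Let $u$ be a smooth solution on $\cM_T$ with admissible data and $\|\Psi(0)\|_{L^2}\le\eta:=\epsilon_1^{1/2}$. Then $\Psi$ is smooth with compact support, and $A$ is bounded together with all derivatives.\\
{\bf Step 1:} The connection is small.\\
Suppose that $\|A\|_W\le\frac14$, and take $\chi,\tau,V$ from Lemma \ref{gauge}. The function $\widetilde\Psi=e^{-i\chi}\Psi$ solves $L\widetilde\Psi=(iV+B)\widetilde\Psi$ and has the same currents as $\Psi$. By (\ref{sol}), (\ref{AJ}) and (\ref{bil}),
\begin{equation}\label{boot}
\|\widetilde\Psi\|_S\le2\|\Psi(0)\|_{L^2}\,,\qquad\|A\|_W\lesssim\eta^2\,.
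\end{equation}
For small $\eta$ this improves the hypothesis. The norm $\|A\|_W$ depends continuously on $T$ and tends to zero with $T$. So (\ref{boot}) holds unconditionally.\\
{\bf Step 2:} Estimate (\ref{Lip}) on $[0,T]$.\\
Let $(\Psi',A')$ belong to a second solution. Let $\chi_1,\tau_1,V_1$ be given by Lemma \ref{gauge} for $A'-A$. Then $\widetilde\Psi'=e^{-i\chi-i\chi_1}\Psi'$ solves $L\widetilde\Psi'=(iV+iV_1+B)\widetilde\Psi'$, and $V+V_1$ is dominated by $\tau+\tau_1\lesssim\eta^2$. Hence $\|\widetilde\Psi'\|_S\le2\eta$. The difference $w=\widetilde\Psi'-\widetilde\Psi$ satisfies
\begin{gather*}
Lw=(iV+B)w+iV_1\widetilde\Psi'\,,\\
J(\Psi'^\pm)-J(\Psi^\pm)=J(w^\pm,\widetilde\Psi'^\pm)+J(\widetilde\Psi^\pm,w^\pm)\,.
\end{gather*}
From (\ref{sol}), (\ref{lin}), (\ref{AJ}) and (\ref{bil}) we obtain
$$ \|w\|_S\le2\|w(0)\|_{L^2}+4\eta\|A'-A\|_W\,,\qquad\|A'-A\|_W\lesssim\eta\|w\|_S\,. $$
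So $\|w\|_S+\|\chi_1\|_{L^\infty}\lesssim\|\Psi'(0)-\Psi(0)\|_{L^2}$. It remains to note that $|\Psi'-\Psi|\le|w|+|\chi_1||\Psi'|$.\\
{\bf Step 3:} Estimate (\ref{H1}) on $[0,T]$.\\
For $j=1,2$ let now $\chi_j,\tau_j,V_j$ be given by Lemma \ref{gauge} for $\partial_jA$, and put $w_j=e^{-i\chi}(\partial_j\Psi-i\chi_j\Psi)$. Differentiating (\ref{D}) we find
$$ Lw_j=(iV+B)w_j+iV_j\widetilde\Psi+G_j\,,\qquad|G_j|\lesssim\delta\big(|\nabla_x\Psi|+|A||\Psi|+|\Psi|\big)\,. $$
The quantity $Z=\|w_1\|_S+\|w_2\|_S+\|\Psi\|_{L^\infty_tH^1_x}$ is finite. Integration by parts with $\operatorname{div}(x/|x|)=1/|x|$ gives
$$\int\frac{|\Psi(t,y)|^2}{|x-y|}\,dy\le2\|\Psi(t)\|_{L^2}\|\nabla_x\Psi(t)\|_{L^2}\,.$$
Hence $\|C[J]\|_{L^\infty}\lesssim\eta Z$ for every field with $|J|\lesssim|\Psi|^2$. Since $\chi_j$ is real,
$$ \partial_jJ(\Psi^\pm)^\mu=2\operatorname{Re}J(w_j^\pm,\widetilde\Psi^\pm)^\mu+\Psi^{\pm*}(\partial_j\Gamma^\mu)\Psi^\pm\,. $$
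So $[\partial_j\cJ]\lesssim\eta Z$ by (\ref{bil}). Now (\ref{AJ}) and (\ref{temp}) show that
$$ \|\chi_j\|_{L^\infty}+\|\tau_j\|_{L^\infty}+\|A\|_{L^\infty}\lesssim\eta Z\,. $$
We apply (\ref{sol}), (\ref{lin}) and (\ref{en}) to $w_j$ and use $|\partial_j\Psi|\le|w_j|+|\chi_j||\Psi|$. The result is $Z\lesssim\|\Psi(0)\|_{H^1}+(\eta^2+\delta)Z$, and the last term can be absorbed.\\
{\bf Step 4:} Continuation.\\
Let $\mathcal H(t)$ be the sum of the $L^2$ norms of $\Psi$, $D_j\Psi$ and $D_jD_l\Psi$. By (\ref{CS}), $|dA|\lesssim|\Psi|^2$ and $|\nabla_xdA|\lesssim|\Psi|(|\Psi|+|D_x\Psi|)$. We commute $D_j$ and $D_jD_l$ with (\ref{D}) and apply the energy estimate. With the diamagnetic and Sobolev inequalities we get
$$ \frac{d\mathcal H}{dt}\lesssim\mathcal H+\big\||\Psi|^2(|\Psi|+|D_x\Psi|)\big\|_{L^2}\lesssim\big(1+\|\Psi\|_{L^8}^2\big)\mathcal H\,,\qquad\|\Psi\|_{L^\infty}\lesssim\mathcal H\,. $$
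Step 3 bounds $\|\Psi\|_{L^8}$ independently of $T$. Thus $du$ is bounded independently of $T$, and the solution exists up to and slightly beyond $t=1$.

\medskip\noindent
{\bf Proof of (\ref{lin}):} Let $\|w\|_S=1$ and $\Pi=\Gamma^\mu\partial_\mu\tau\ge0$. For $\Delta>0$ and integers $0\le l\le\|\tau\|_{L^\infty}/\Delta$ put
$$ \Omega_l=\{\tau\ge l\Delta\}\,,\qquad E_l=\Omega_l\setminus\Omega_{l+1}\,,\qquad\tau^{(l)}=\min\big((\tau-l\Delta)_+,\Delta\big)\,. $$
The $\Omega_l$ are future sets. For a free wave $U$ the conservation of $J(U)$ gives
$$ \int_{E_l}U^*\Pi U\,dx\,dt=\int_{\cM_T}J(U)^\mu\partial_\mu\tau^{(l)}\,dx\,dt\le\Delta\|U(0)\|_{L^2}^2\,. $$
The expression $(\int_{E_l}w^*\Pi w)^{\frac12}$ is a continuous seminorm on $L^2(\cM_T)$. It is at most $\Delta^{\frac12}$ on atoms, and therefore on $w$. From $\pm V\le\Pi$ we have $|U^*Vw|^2\le(U^*\Pi U)(w^*\Pi w)$. By duality, $w^{(l)}=L^{-1}(\one_{E_l}Vw)$ thus satisfies $\|w^{(l)}(t)\|_{L^2}\le\Delta$ for all $t$.

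Let $U_l$ be the free wave with $U_l(T)=w^{(l)}(T)$. We exhaust $E_l$ by compact sets and use the finite speed of propagation, forward and backward in time. This shows that $w^{(l)}=0$ almost everywhere outside $\Omega_l$, and $w^{(l)}=U_l$ almost everywhere in $\Omega_{l+1}$. Consequently
$$ L^{-1}(Vw)=\sum_l\one_{\Omega_{l+1}}U_l+\sum_l\one_{E_l}w^{(l)}\,. $$
The first sum has $S$ norm at most $\|\tau\|_{L^\infty}+\Delta$. The $E_l$ are disjoint, so the squared $L^2$ norm of the second sum is at most $\Delta(\|\tau\|_{L^\infty}+\Delta)$. Balls of $S$ are closed in $L^2$, and (\ref{lin}) follows as $\Delta\to0$.

\medskip\noindent
{\bf Proof of (\ref{bil}):}\\
{\bf 1.} \emph{Winding numbers.} Let $J\in L^\infty_t(L^1_x\cap L^\infty_x)$ be a smooth causal field with $J^0>0$. Its flow lines $Y_y$, with $Y_y(0)=y$, are causal curves. Put $m(t,y)=J^0(t,Y_y(t))\det\partial_yY_y(t)$. Then
$$\int m(t,y)\,dy=\|J^0(t)\|_{L^1}\,,\qquad\iint|\partial_tm|\,dy\,dt=\|\partial_\mu J^\mu\|_{L^1}\,.$$
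Let $\gamma:I\to\R^2$ be causal. The points $y$ for which $Y_y$ meets $\gamma$ form a Lipschitz curve, hence a null set. Since $2\pi K=\nabla\arg$, a change of variables gives, for every Borel set $\Omega$,
\begin{equation}\label{wind}
\int_\gamma C[\one_\Omega J]=\frac1{2\pi}\int_{\R^2}\int_I\one_\Omega(t,Y_y(t))\,m(t,y)\,\frac d{dt}\arg\big(\gamma(t)-Y_y(t)\big)\,dt\,dy\,.
\end{equation}
The inequalities deduced from (\ref{wind}) below remain true for $J^0\ge0$. One adds the divergence free field $ce^{-|x|^2}\partial_t$ and lets $c\downarrow0$.\\
{\bf 2.} \emph{Null geodesics.} Let $\gamma$ be a null geodesic. Extended to $t=0$, it is a characteristic of some $z_\alpha$, so $z_\alpha$ is constant on $\gamma$. Let $Y$ be a causal curve disjoint from $\gamma$. The function $z_\alpha(t,Y)-z_\alpha(t,\gamma)$ is nondecreasing, and $\omega_\alpha\cdot\nabla_xz_\alpha<0$. So $\gamma-Y$ avoids the ray $\R_+\omega_\alpha$ while this function is $\le0$, and it avoids the opposite ray afterwards. Therefore the increment of $\arg(\gamma-Y)$ over any interval is at most $4\pi$ in modulus. Integrating by parts in (\ref{wind}) we obtain
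\begin{equation}\label{null}
\Big|\int_\gamma C[J]\Big|\le2\|J^0\|_{L^\infty_tL^1_x}+2\|\partial_\mu J^\mu\|_{L^1}\,.
\end{equation}
The end points $q_1,q_2$ of an arbitrary causal curve can be joined by a causal curve made of at most two null geodesic segments. Indeed, follow any null geodesic from $q_1$ to its last point in the causal past of $q_2$. This point is not in the chronological past of $q_2$. So it equals $q_2$ or is joined to $q_2$ by a null geodesic.\\
{\bf 3.} \emph{Approximate free waves.} With $\lambda,\vartheta$ from (\ref{dz}) define
$$ Pf=\int_\T a\,H^f_z(\alpha,z_\alpha)\,d\alpha\,,\qquad a(t,x,\alpha)=(\det h)^{\frac14}\lambda\,(\partial_\alpha\vartheta)^{\frac12}\,\be(\vartheta)\,. $$
We have $a=\be(\alpha)+O(\delta)$ and $(\Gamma^\mu\partial_\mu z_\alpha)a=0$. By Proposition \ref{FIO}, $P$ extends to $L^2$ and
\begin{equation}\label{par}
\|Pf\|_{L^\infty_tL^2_x}\lesssim\|f\|_{L^2}\,,\qquad\|Pf(0)-f\|_{L^2}+\|LPf\|_{L^\infty_tL^2_x}\lesssim\delta\|f\|_{L^2}\,.
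\end{equation}
We claim that
\begin{equation}\label{JP}
[J(Pf)]\lesssim\|f\|_{L^2}^2\,.
\end{equation}
By lower semicontinuity we may assume $\widehat f\in C_0^\infty(\R^2\setminus\{0\})$. Then $f$ is a finite sum of Littlewood-Paley pieces $f_N$, $N\in2^{\mathbb Z}$, with profiles $H^N=H^{f_N}$, and
$$ J(Pf)=\operatorname{Re}\sum_{M\le N}c_{NM}J(Pf_N,Pf_M)\,,\qquad c_{NM}\in\{1,2\}\,. $$
Let a prime indicate evaluation at $\alpha'$, and let $\vartheta_\pm=\frac12(\vartheta\pm\vartheta')$. Direct computation gives
\begin{align*}
\big(\be(\vartheta')^*\sigma^\mu\be(\vartheta)\big)_{\mu=0,1,2}&=e^{i\vartheta_-}(\cos\vartheta_-,\cos\vartheta_+,\sin\vartheta_+)\,,\\
dz_\alpha\wedge dz_{\alpha'}&=-2\lambda\lambda'\sin\vartheta_-\big(\cos\vartheta_-\,e^1\wedge e^2\\
&\hspace{6em}+\cos\vartheta_+\,e^2\wedge e^0+\sin\vartheta_+\,e^0\wedge e^1\big)\,.
\end{align*}
As $e^0\wedge e^1\wedge e^2=(\det h)^{\frac12}dt\wedge dx^1\wedge dx^2$, this exhibits the current as a null form:
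$$ \star J(a,a')=k\,dz_\alpha\wedge dz_{\alpha'}\,,\qquad k=-\tfrac12(\partial_\alpha\vartheta\,\partial_{\alpha'}\vartheta')^{\frac12}(\cot\vartheta_-+i)\,. $$
The function $(\alpha-\alpha')k$ is smooth near the diagonal and equals $-1$ on it. This was the reason for the choice of $a$. Hence
$$ k=-\tfrac12\cot\tfrac{\alpha-\alpha'}2+\tilde k\,,\qquad\tilde k(t,x,\alpha,\alpha')=-\tfrac i2+O(\delta)\,. $$
Define a smooth one-form $\mathcal A_{NM}$ and a smooth vector field $\cE_{NM}$ by
\begin{align*}
\mathcal A_{NM}&=\mathrm{p.v.}\iint k\,H^N(\alpha,z_\alpha)\,d\big(\overline{H^M(\alpha',z_{\alpha'})}\big)\,d\alpha\,d\alpha'\,,\\
\star\cE_{NM}&=\iint H^N(\alpha,z_\alpha)\,\overline{H^M_z(\alpha',z_{\alpha'})}\,\big(d\tilde k\wedge dz_{\alpha'}\big)\,d\alpha\,d\alpha'\,,
\end{align*}
where the exterior derivatives are taken in $(t,x)$. Then
\begin{equation}\label{pot}
d\mathcal A_{NM}=\star\big(J(Pf_N,Pf_M)+\cE_{NM}\big)\,.
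\end{equation}
{\bf 3.1.} We have $\|\mathcal A_{NM}\|_W\lesssim(M/N)^{\frac14}\|f_N\|_{L^2}\|f_M\|_{L^2}$. For the cotangent this is (\ref{tr2}). Along a causal curve on $[t_1,t_2]$ we write $\tilde k(t)=\tilde k(t_1)+\int_{t_1}^t\frac{d\tilde k}{dt'}dt'$. Both $\tilde k(t_1)$ and $d\tilde k/dt'$ are bounded kernels, and we apply (\ref{tr2}) to them on $[t_1,t_2]$ and $[t',t_2]$ respectively.\\
{\bf 3.2.} We have $[\cE_{NM}]\lesssim(M/N)^{\frac1{12}}\|f_N\|_{L^2}\|f_M\|_{L^2}$. To see this, expand $d\tilde k\wedge dz_{\alpha'}=\sum_ne^{in\alpha}\,\overline{b_n(t,x,\alpha')}$. The $b_n$ vanish for $|x|\ge6$, and $\sum_n\|b_n\|_{C^{k_0-10}}\lesssim1$. Thus $|\cE_{NM}|\lesssim F_1F_2$ with
$$ F_1=\int|H^N(\alpha,z_\alpha)|\,d\alpha\,,\qquad F_2=\sum_n\Big|\int b_nH^M_z(\alpha',z_{\alpha'})\,d\alpha'\Big|\,. $$
Proposition \ref{FIO} gives $\|F_2(t)\|_{L^2}\lesssim\|f_M\|_{L^2}$, and Bernstein's inequality in $z$ gives $\|F_2(t)\|_{L^\infty}\lesssim M\|f_M\|_{L^2}$. So $\|F_2(t)\|_{L^{24/11}}\lesssim M^{\frac1{12}}\|f_M\|_{L^2}$. Let $\gamma$ be a piece of $\gamma^v_{y_0}$, and use the coordinates $x=\gamma^v_y(t)$. By the inequalities of H\"older and Minkowski and by (\ref{tr1}),
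\begin{align*}
\Big|\int_\gamma C[\cE_{NM}]\Big|&\lesssim\int_{|y|\le8}\int_0^T\frac{F_1F_2}{|y-y_0|}\,dt\,dy\lesssim\|F_1\|_{L^\infty_yL^2_t}\|F_2\|_{L^{24/11}_yL^2_t}\\
&\lesssim(1+N)^{-\frac16}M^{\frac1{12}}\|f_N\|_{L^2}\|f_M\|_{L^2}\,.
\end{align*}
This suffices, because $(1+N)^{-\frac16}\le N^{-\frac1{12}}$.\\
{\bf 3.3.} Let $\mathcal A=\operatorname{Re}\sum c_{NM}\mathcal A_{NM}$ and $\cE=\operatorname{Re}\sum c_{NM}\cE_{NM}$. Schur's test gives $\|\mathcal A\|_W+[\cE]\lesssim\|f\|_{L^2}^2$. By (\ref{pot}) the rapidly decreasing field $J(Pf)+\cE$ is divergence free, and the form $C[J(Pf)]+C[\cE]-\mathcal A$ is closed, hence exact. Given a causal curve $\gamma$, let $\gamma'$ be the broken null geodesic from 2 with the same end points. Then
$$ \Big|\int_\gamma C[J(Pf)]\Big|\le\Big|\int_{\gamma'}C[J(Pf)]\Big|+2\|\mathcal A\|_W+2[\cE]\lesssim\|f\|^2_{L^2} $$
by (\ref{null}) and (\ref{par}). This proves (\ref{JP}).\\
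{\bf 4.} \emph{Free waves.} Let $Q(t)f=\mathcal U(0,t)\big((Pf)(t)\big)$. By (\ref{par}), $Q(t)-I$ and the strong derivative $Q'(t)$ have operator norm $\lesssim\delta$. For a free wave $U$ put $f(t)=Q(t)^{-1}U(0)$. Then $\|f(t)\|_{L^2}+\|f'(t)\|_{L^2}\lesssim\|U(0)\|_{L^2}$ and
$$ U=P\big(f(0)\big)+\int_0^T\one_{\{t>t'\}}P\big(f'(t')\big)\,dt'\,. $$
Multiplication by $\one_{\{t>t'\}}$ does not increase $[\,\cdot\,]$. So the polarized form of (\ref{JP}) gives
\begin{equation}\label{JU}
[J(U)]\lesssim\|U(0)\|_{L^2}^2\,.
\end{equation}
{\bf 5.} \emph{Truncation.} Let $\Omega$ be a future set and $U$ a free wave with $U(0)\in C_0^\infty$. We show that
\begin{equation}\label{trunc}
[\one_\Omega J(U)]\le[J(U)]+\|U(0)\|_{L^2}^2\,.
\end{equation}
If $\gamma$ is causal and $x_0$ is one of its values, then $\gamma_c=x_0+c(\gamma-x_0)$ is causal for $0\le c\le1$. Indeed, $|\gamma_c-\gamma|\le2(1-c)$, so the $h$-speed of $\gamma_c$ is at most $c(1+C\delta(1-c))\le1$.

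Suppose that $Y$ and $\gamma$ are causal on $[t_1,t_2]$, that $Y$ lies in $\Omega$ and that $\gamma$ lies outside $\Omega$. Contract $Y$ towards $Y(t_1)$ and $\gamma$ towards $\gamma(t_2)$. The curve $Y_c$ starts in $\Omega$ and so stays in $\Omega$. The curve $\gamma_c$ ends outside $\Omega$ and so never meets $\Omega$. With $x_*=\gamma(t_2)-Y(t_1)$ it follows that
$$ (1-c)x_*+c\big(\gamma(t)-Y(t)\big)=\gamma_c(t)-Y_c(t)\ne0\qquad(0\le c\le1)\,. $$
Thus $\gamma-Y$ avoids the ray $-\R_+x_*$, and the increment of $\arg(\gamma-Y)$ is at most $2\pi$ in modulus. The same holds with the roles of $Y$ and $\gamma$ exchanged.

Now apply (\ref{wind}) to $J=J(U)$, for which $m$ does not depend on $t$. Let $t_\gamma$ and $t_y$ be the infima of the times in $I$ at which $\gamma$ and $Y_y$ lie in $\Omega$, or $\max I$ if there are no such times. The inner integral in (\ref{wind}) extends over $[t_y,\max I]$. Between $t_y$ and $t_\gamma$ exactly one of the two curves lies in $\Omega$. So replacing $t_y$ by $t_\gamma$ changes this integral by at most $2\pi m$. After the replacement, the right side of (\ref{wind}) is the integral of $C[J(U)]$ over a piece of $\gamma$. This proves (\ref{trunc}).\\
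{\bf 6.} For two atoms we have $J(\one_\Omega U,\one_{\Omega'}U')=\one_{\Omega\cap\Omega'}J(U,U')$, and $\Omega\cap\Omega'$ is a future set. By polarization, (\ref{JU}) and (\ref{trunc}) give (\ref{bil}) for atoms with data in $C_0^\infty$. The general case follows by convexity and lower semicontinuity. This completes the proof of part 1.

\medskip\noindent
{\bf Proof of part 2 of Theorem \ref{Theorem}:}\\
{\bf Step 1:} Rescaling.\\
Choose $t_1<t(p)$ with $E(u,\cK_{t_1}(p))<\epsilon_0$ and $r=t(p)-t_1$ small. Take coordinates on $\Sigma$ with $x(p)=0$ and $h(p)=I$. We pull back by $(t,x)\mapsto(t_1+rt,rx)$ and divide the metric by $r^2e^{2\varphi(p)}$. This preserves the equation and the energy, and $p$ becomes $(1,0)$. As $r\to0$ the metric converges smoothly on compact sets to the Minkowski metric. For small $r$ it therefore agrees on $|(t,x)|\le3$ with an almost flat metric.

The base $\mathcal D$ of the rescaled cone is bounded by the curve traced out by the null geodesics through $p$. This curve converges smoothly to the unit circle. For small $r$, $\mathcal D$ is thus the image of the closed unit disc under a diffeomorphism of $\R^2$ with bi-Lipschitz constant at most $2$.\\
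{\bf Step 2:} Extension of the data.\\
Let $(\bar u_0,\bar u_1)$ be the Cauchy data of the rescaled map. They are smooth near $\mathcal D$. We construct admissible data of energy $\lesssim\epsilon_0$ which agree with them near $\mathcal D$. By Step 1 we may assume for this purpose that $\mathcal D$ is the unit disc.

For small $\varepsilon>0$ let $\Theta(x)=\varrho(|x|)x/|x|$. Here $\varrho$ is smooth, $0\le\varrho\le1+2\varepsilon$, $|\varrho'(\rho)|\lesssim\min(1,\rho^{-2})$, and
$$ \varrho(\rho)=\rho\ \text{ on }[0,1+\varepsilon]\,,\quad\varrho(\rho)=\rho^{-1}\ \text{ on }[1+2\varepsilon,\varepsilon^{-1}]\,,\quad\varrho=0\ \text{ on }[2\varepsilon^{-1},\infty)\,. $$
The Dirichlet integral is invariant under inversion. So as $\varepsilon\to0$ the Dirichlet integral of $\bar u_0\circ\Theta$ tends to twice that of $\bar u_0$ on the disc. As velocity we take $\bar u_1\circ\Theta$, multiplied by a cut-off which equals $1$ for $|x|\le1+\varepsilon$ and $0$ for $|x|\ge1+2\varepsilon$. For small $\varepsilon$ these data have the required properties.\\
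{\bf Step 3:} Conclusion.\\
We fix $\epsilon_0$ as a small absolute multiple of $\epsilon_1$. By part 1 the extended data have a smooth solution up to and beyond the time of $p$. Undo the scaling, and use this solution for $t\ge t_1$ and $u$ for $t\le t_1$. The Cauchy data agree near $\cK_{t_1}(p)$, so the result is a smooth solution near $\cK(p)$. By uniqueness it coincides with $u$ on $\cK(p)\setminus\{p\}$.

\medskip\noindent
{\bf Proof of part 3 of Theorem \ref{Theorem}:} By time reversal it suffices to consider $t\ge0$. Let $\mathcal G$ be the set of points $q$ such that a smooth solution exists near $\cK(q)$. This set is open and contains the initial surface. By uniqueness the solutions fit together to a smooth solution $u$ on $\mathcal G$.

Suppose that $q\notin\mathcal G$, and choose $p$ with minimal $t(p)$ in the compact set $\cK(q)\setminus\mathcal G$. Then $t(p)>0$ and $\cK(p)\setminus\{p\}\subset\mathcal G$. The field $\partial_t$ is a timelike Killing field. The energy inequality in $\cK(p)$ therefore gives, for $t<t(p)$,
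$$ E(u,\cK_t(p))\,\inf_\Sigma e^\varphi\le\frac12\int_\Sigma e^\varphi\big(|u_1|^2+|du_0|_h^2\big)\,d\mu_h<\epsilon_0\inf_\Sigma e^\varphi\,. $$
By part 2, $p\in\mathcal G$, which is a contradiction.
\end{proof}

\end{document}
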